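\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\bN}{\boldsymbol{N}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bq}{\boldsymbol{q}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\bJ}{\boldsymbol{J}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bB}{\boldsymbol{B}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bXi}{\boldsymbol{\Xi}}
\newcommand{\bL}{\boldsymbol{\Lambda}}

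\begin{document}

\title[Degenerate Cahn--Hilliard and anisotropic surface diffusion]
{Convergence of the degenerate Cahn--Hilliard equation to anisotropic
surface diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35K65, 53E40, 35B25, 65M12}
\keywords{anisotropic surface diffusion, degenerate Cahn--Hilliard equation,
sharp-interface limit, relative energy, structure-preserving}

\begin{abstract}
We prove that the Cahn--Hilliard equation with the degenerate mobility $1-u^2$
converges to surface diffusion as the interface width $\eps$ tends to zero.
Cahn, Elliott and Novick-Cohen derived this limit formally in 1996. The result
holds in every dimension $d\ge2$ and for every smooth, weakly anisotropic
surface energy density $\gamma(\bn)$, even or not. It covers the double obstacle
potential and the logarithmic potential at temperatures
$\theta=o(1/|\ln\eps|)$. As long as the limiting surface is smooth and embedded,
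every energy-dissipating weak solution with suitably prepared data has an $L^1$
error of order at most $\eps^{1/4}+(\theta|\ln\eps|)^{1/2}$. The proof combines
an antisymmetric flux matrix, through which only the gradient of the chemical
potential enters the relative energy balance, with a one-sided estimate for the
failure of energy equipartition. The weak solutions are constructed by a
mass-conserving and unconditionally energy-stable time discretization, which
therefore also converges to anisotropic surface diffusion.
\end{abstract}

\maketitle

\section{Introduction}

Surface diffusion changes the shape of a solid by moving atoms along its
boundary \cite{Mullins}. In a crystal, the energy that drives this transport
depends on the orientation of the boundary. The resulting anisotropic flow is
the basic model for the smoothing, retraction and break-up of small solid
structures, in particular for the dewetting of thin films \cite{CT,JBTS}.

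Let $\Gamma(t)$ be a closed hypersurface in dimension $d\ge2$ with outward unit
normal $\bn$, and let $\gamma>0$ be the surface energy density, extended
one-homogeneously to $\R^d$. The surface energy is
$W(\Gamma)=\int_\Gamma\gamma(\bn)\,dA$, and anisotropic surface diffusion is
the law
\begin{equation}\label{eq:SD}
 V_n=\Delta_\Gamma\mu,\qquad \mu=\nabla_\Gamma\cdot\bxi,\qquad
 \bxi=D\gamma(\bn).
\end{equation}
Here $V_n$ is the normal velocity, $\mu$ is the chemical potential and $\bxi$ is
the Cahn--Hoffman vector. The flow keeps the enclosed volume fixed and lowers
$W$.

Two families of approximations to \eqref{eq:SD} are in common use. Parametric
finite element methods move a triangulated surface \cite{BGN,BZ}. Bao and Li
\cite{BL} gave such a method that retains both geometric properties for $d=2,3$
and for a large class of non-even $\gamma$. Convergence proofs for methods of
this type have recently appeared for mean curvature flow \cite{Li,Rao}. A
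parametric method cannot change topology by itself, however, whereas surface
diffusion can produce self-intersections \cite{GI} and pinch-off \cite{Wheeler}.
Such events are usually computed with a phase-field model
\cite{BBG,RRV,JBTS,GKNZ}. The classical one is the degenerate Cahn--Hilliard
equation
\begin{equation}\label{eq:CH}
\beg in{aligned}
 c_0^2\,\eps\,\partial_tu&=\nabla\cdot\big(\beta(\nabla u)(1-u^2)\nabla w\big),
 \qquad c_0=\frac\pi4,\\
 w&=-\eps\,\nabla\cdot\big(\gamma(\nabla u)D\gamma(\nabla u)\big)
 +\frac1\eps F'(u),
\end{aligned}
\end{equation}
for an order parameter $u\in[-1,1]$. The potential is
\begin{equation}\label{eq:F}
 F(u)=\frac{1-u^2}{2}+\theta\,G(u),\qquad
 G(u)=\frac{1+u}2\ln\frac{1+u}2+\frac{1-u}2\ln\frac{1-u}2,
\end{equation}
where $\theta\ge0$ is the temperature. The case $\theta=0$ is the double
obstacle potential. The factor $\beta$ compensates for the dependence of the
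layer width on the orientation, as in \cite{GKNZ}. It equals $1$ in the
isotropic case.

The use of \eqref{eq:CH} rests on formal asymptotics. Cahn, Elliott and
Novick-Cohen \cite{CENC} derived the isotropic limit for $\theta=0$ and for
$\theta=O(\eps^\alpha)$, $\alpha>0$. Anisotropic versions were derived in
\cite{DMW,GKNZ}. The limit is delicate: with the quartic potential and the same
mobility, the formal analysis of Lee, M\"unch and S\"uli \cite{LMS} finds bulk
diffusion at leading order. For fixed $\eps$, weak solutions were constructed by
Elliott and Garcke \cite{EG} and, with anisotropy, by Garcke, Knopf and Signori
\cite{GKS}. Rigorous sharp-interface limits are available for constant mobility
\cite{ABC,Chen} and, under an energy convergence hypothesis, for a mobility that
vanishes in one phase \cite{KL}. In those cases the limit is driven by bulk
diffusion. We know of no proof that \eqref{eq:CH} converges to surface
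diffusion, even for $d=2$, $\gamma(\bn)\equiv1$ and $\theta=0$. The difficulty
is that the dissipation controls only $\nabla w$, and only inside the layer. It
gives no bound on $w$ itself, which can be very large on small droplets.

This paper proves the limit, with a rate and without any assumption on the
shape of the diffuse interface at positive times. The work has two parts.

\medskip
\textbf{A. Derivation.} We put \eqref{eq:SD} in a form that can be compared with
a rough phase field.
\begin{itemize}
\item We encode the surface flux in an antisymmetric \emph{flux matrix} $\bA$.
Its divergence is a solenoidal velocity field that transports $\Gamma(t)$
(Theorem \ref{thm:flux}). Testing with this field involves $\nabla w$ but not
$w$.
\item A solenoidal field necessarily changes the width of a layer whose energy
decreases. We choose the tangential velocity so that this stretching has a sign
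at every point of $\Gamma(t)$.
\item We construct weak solutions of \eqref{eq:CH} by a structure-preserving
time discretization (Theorem \ref{thm:exist}). No relation between
$\gamma(-\bn)$ and $\gamma(\bn)$ is required.
\end{itemize}

\textbf{B. Analysis.} We prove the error estimate (Theorem \ref{thm:main}).
\begin{itemize}
\item A pointwise estimate (Lemma \ref{lem:local}) bounds the remainder in the
relative energy balance, apart from the stretching rate times the
\emph{discrepancy}, that is, the difference between potential and gradient
energy.
\item We bound that term from the side that is needed (Theorem \ref{thm:disc}),
using a test function that depends on the sign of $w$.
\end{itemize}

The relative energy method for diffuse interfaces is due to Fischer, Laux and
Simon \cite{FLS}. Its anisotropic form is due to Laux, Stinson and Ullrich
\cite{LSU}. Solenoidal velocity extensions and weighted volume errors appear in
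\cite{Laux}, and the stretching term is a known obstacle in two-phase flow
\cite{AFM}. We use these ideas freely. The flux matrix, the choice of tangential
velocity and the one-sided discrepancy estimate are what make the method work
for surface diffusion.

Section 2 constructs the flux matrix. Section 3 defines weak solutions and the
scheme, and states the main result. Section 4 proves it, assuming the
discrepancy estimate, which is established in Section 5. Section 6 proves the
existence of weak solutions, and Section 7 concludes. Two technical lemmas are
proved in Appendix A.

\section{A calibrated formulation}

\subsection{Mathematical formulation}
We work on a flat torus $\T=\R^d/(L\mathbb Z)^d$, $d\ge2$. Integrals without a
domain are over $\T$, and $\|\cdot\|$ is the $L^2(\T)$ norm. For a vector field,
$(\nabla\bv)_{ij}=\partial_jv_i$.

We assume that $\gamma$ is one-homogeneous, positive and smooth on
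$\R^d\setminus\{\boldsymbol0\}$. We also assume that it is \emph{weakly
anisotropic}: $D^2\gamma(\bn)$ is positive definite on $\bn^\perp$ for every
unit vector $\bn$. This is the condition for \eqref{eq:SD} to be parabolic. Put
$a=\gamma^2/2$. Then $D^2a=D\gamma\,D\gamma^T+\gamma D^2\gamma$ is bounded and
uniformly positive definite away from the origin. Hence $Da$ is Lipschitz and
one-homogeneous, $Da(\bp)\cdot\bp=\gamma(\bp)^2$, and
\begin{equation}\label{eq:breg}
 c|\bp-\bp'|^2\le a(\bp)-a(\bp')-Da(\bp')\cdot(\bp-\bp')\le C|\bp-\bp'|^2 .
\end{equation}

The function $\beta:\R^d\to(0,\infty)$ is continuous, is smooth on the unit
sphere, and satisfies $\beta(\bp)=\beta(\bp/|\bp|)$ for $|\bp|\ge1$. The
limiting flow is
\begin{equation}\label{eq:flow}
 V_n=\nabla_\Gamma\cdot\bJ,\qquad
 \bJ=\beta(\bn)\gamma(\bn)\nabla_\Gamma\mu,\qquad \mu=\nabla_\Gamma\cdot\bxi .
\end{equation}
The choice $\beta=1/\gamma$ on the unit sphere gives \eqref{eq:SD}.

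Fix a smooth solution $\Gamma(t)=\partial\Omega(t)\neq\emptyset$, $0\le t\le T$,
of \eqref{eq:flow}, consisting of closed embedded hypersurfaces. They need not
be connected. Outside Section 6, the constants $c,C>0$ and those in $O(\cdot)$
depend only on $\T,\gamma,\beta$ and this solution.

Let $s$ be the signed distance to $\Gamma(t)$, positive outside $\Omega(t)$, and
let $\chi=\operatorname{sign}s$. Choose $r>0$ so that $s$ is smooth on
$\{|s|\le 2r\}$, and put $U=\{|s|<r\}$. Functions on $\Gamma(t)$ are extended to
$U$ constantly along normals. Thus $\bn=\nabla s$ and $\bxi=D\gamma(\bn)$ in
$U$. We set
\[
 \bN=\bn/\gamma(\bn),\qquad\text{so that}\qquad
 \gamma(\bN)=1,\quad Da(\bN)=D\gamma(\bN)=\bxi .
\]
Choose smooth functions $\zeta=\zeta(s)$ and $\vartheta=\vartheta(s)$ as
follows. The function $\zeta$ takes values in $[0,1]$, equals $1-s^2$ near $0$,
is less than $1$ for $s\ne0$, and vanishes for $|s|\ge r$. The function
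$\vartheta$ is odd and nondecreasing, equals $s$ near $0$, and is constant for
$s\ge r$. Then
\begin{equation}\label{eq:cut}
 cs^2\le1-\zeta\le Cs^2,\qquad c|s|\le|\vartheta|=\chi\vartheta
 \qquad\text{on }\T.
\end{equation}

\subsection{A flux matrix and a conservative velocity field}

\begin{theorem}[Flux matrix]\label{thm:flux}
There is a smooth antisymmetric matrix field $\bA$ on $\T\times[0,T]$, vanishing
outside $U$, such that the vector field $\bB=\nabla\cdot\bA$, with components
$B_j=\sum_i\partial_iA_{ij}$, satisfies
\begin{equation}\label{eq:AB}
 \nabla\cdot\bB=0,\qquad
 \nabla\cdot(\bA\nabla v)=\bB\cdot\nabla v\quad\text{for all smooth }v,
\end{equation}
and, on $\Gamma(t)$,
\begin{equation}\label{eq:onG}
 \bA\bn=\bJ,\qquad \bB\cdot\bn=V_n,\qquad
 \bn\cdot\nabla\bB\,\bxi=\beta(\bn)\gamma(\bn)|\nabla_\Gamma\mu|^2\ge0 .
\end{equation}
\end{theorem}

\begin{proof}
The identities \eqref{eq:AB} hold for any antisymmetric field. Put
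$\bA_0=\bJ\bn^T-\bn\bJ^T$. Since $\bJ\cdot\bn=0$ and $\partial_{\bn}\bJ=0$, we
have $\bA_0\bn=\bJ$ and $(\nabla\cdot\bA_0)\cdot\bn=\nabla_\Gamma\cdot\bJ=V_n$
on $\Gamma$. The field
\[
 \bB_\Gamma=\frac{V_n\bxi-\mu\bJ}{\gamma(\bn)}
\]
also has normal component $V_n$, because $\bxi\cdot\bn=\gamma(\bn)$. So
$\bb=\bB_\Gamma-(\nabla\cdot\bA_0)|_\Gamma$ is tangential. Define
\[
 \bA=\zeta\,\big[\bA_0+s\,(\bn\bb^T-\bb\bn^T)\big].
\]
On $\Gamma$ we get $\bA\bn=\bJ$ and $\bB=\nabla\cdot\bA_0+\bb=\bB_\Gamma$.

For the last identity, consider
\[
 \mathcal L(\bv)=\big(\gamma(\bn)I_d-\bn\bxi^T\big):\nabla_\Gamma\bv
 =\gamma(\bn)\nabla\cdot\bv-\bn\cdot\nabla\bv\,\bxi .
\]
This is the integrand of the conservative formulation in \cite{BL}, and it
depends only on $\bv|_\Gamma$. Since $D^2\gamma(\bn)\bn=\boldsymbol0$, we have
$\bn^T\nabla_\Gamma\bxi=\boldsymbol0$. Therefore
$\mathcal L(f\bxi)=\gamma(\bn)f\mu$ for every scalar $f$. If $\bv$ is
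tangential, the symmetry of $\nabla_\Gamma\bn$ gives
\[
 -\bn\cdot\nabla_\Gamma\bv\,\bxi=\bv\cdot\nabla_\Gamma\bn\,\bxi
 =\bv\cdot\nabla_\Gamma\gamma(\bn),
\]
so that $\mathcal L(\bv)=\nabla_\Gamma\cdot(\gamma(\bn)\bv)$. Using
$\nabla\cdot\bB=0$, we conclude that
\[
 -\bn\cdot\nabla\bB\,\bxi=\mathcal L(\bB_\Gamma)
 =\mu V_n-\nabla_\Gamma\cdot(\mu\bJ)=-\bJ\cdot\nabla_\Gamma\mu. \qedhere
\]
\end{proof}

We shall use the following smooth fields on $\T\times[0,T]$:
\begin{equation}\label{eq:fields}
\begin{aligned}
 \bXi&=\zeta\bxi, & g&=\zeta\,\beta(\bn)|\nabla_\Gamma\mu|^2\ge0,\\
 \phi&=\nabla\cdot\bXi-\vartheta,\qquad &
 k&=\zeta\,\gamma(\bn)\,\bn\cdot\nabla\phi .
\end{aligned}
\end{equation}
On $\Gamma$ we have $\partial_{\bn}\bXi=\boldsymbol0$, hence $\phi=\mu$ and
$\nabla\phi-k\bN=\nabla_\Gamma\mu$. By \eqref{eq:onG},
\begin{equation}\label{eq:match}
 \bN\cdot\nabla\bB\,\bxi=g+O(|s|),\qquad
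 \beta(\bn)(\nabla\phi-k\bN)=\bA\bN+O(|s|)\qquad\text{in }U.
\end{equation}
Let $D_t=\partial_t+\bB\cdot\nabla$. Since $\partial_ts=-V_n$ on $\Gamma$, there
is a smooth function $\lambda$ with
\begin{equation}\label{eq:transport}
 D_ts=\lambda s,\qquad
 D_t\bn=\lambda\bn+s\nabla\lambda-(\nabla\bB)^T\bn\qquad\text{in }U.
\end{equation}

\section{A structure-preserving phase-field approximation}

\subsection{Weak solutions and a time discretization}
The energy of \eqref{eq:CH} is
\[
 E_\eps(u)=\int\Big(\eps\,a(\nabla u)+\frac1\eps F(u)\Big).
\]
For a function $u$ with $|u|\le1$ we abbreviate
\[
 \bp=\sqrt\eps\,\nabla u,\qquad \rho=\sqrt{(1-u^2)/\eps},\qquad
 \beta_u=\beta(\nabla u).
\]
Recall that $\nabla u=\boldsymbol0$ almost everywhere on $\{|u|=1\}$. The
following notion of solution is of the type used in \cite{EG}, with the energy
inequality included.

\begin{definition}[Weak solution]\label{def:weak}
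Let $u_0\in H^1(\T)$ with $|u_0|\le1$. A weak solution of \eqref{eq:CH} is a
function
\[
 u\in C([0,T];L^2)\cap L^\infty(0,T;H^1)\cap L^2(0,T;H^2),
\]
with $|u|\le1$ and $u(0)=u_0$, together with a field
$\bj\in L^2(\T\times(0,T))^d$, such that the following hold.
\begin{enumerate}
\item[(i)] $c_0\,\partial_tu=\nabla\cdot(\sqrt{\beta_u}\,\rho\,\bj)$ in the
sense of distributions.
\item[(ii)] On $\{|u|<1\}$ define
\[
 w=-\eps\nabla\cdot Da(\nabla u)+\frac1\eps F'(u),\qquad
 \nabla w:=\frac{c_0\,\bj}{\sqrt{\beta_u}\,\rho}.
\]
For almost every $t$ and all $f\in C^1_c(-1,1)$,
\[
 \nabla\big(f(u)w\big)=f(u)\nabla w+wf'(u)\nabla u
\]
in the sense of distributions, all terms being zero on $\{|u|=1\}$.
\item[(iii)] $E_\eps(u(t))+\int_0^t\|\bj\|^2\,dt'\le E_\eps(u_0)$ for all
$t\in[0,T]$.
\end{enumerate}
\end{definition}

To construct solutions we use the convex--concave splitting of \cite{ES}. Let
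$0<\tau<1$, $\delta=\tau^{1/4}$, $u^0=u_0$ and
\[
 \mathcal K=\Big\{v\in H^1(\T):\ |v|\le1,\ \int v=\int u_0\Big\}.
\]
Given $u^m\in\mathcal K$, put
$M^m=c_0^{-2}\eps^{-1}\beta(\nabla u^m)\big(1-(u^m)^2+\delta\big)$. For $v$ of
mean zero, let $\|v\|_m^2=\int M^m|\nabla w_v|^2$, where
$\nabla\cdot(M^m\nabla w_v)=v$. The scheme is
\begin{equation}\label{eq:scheme}
 u^{m+1}=\operatorname*{arg\,min}_{v\in\mathcal K}
 \Big\{\int\Big(\eps a(\nabla v)+\frac\theta\eps G(v)-\frac1\eps u^mv\Big)
 +\frac1{2\tau}\|v-u^m\|_m^2\Big\}.
\end{equation}
Set $u_\tau(t)=u^{m+1}$ for $m\tau<t\le(m+1)\tau$, and $u_\tau(0)=u_0$.

\begin{theorem}[Structure preservation and existence]\label{thm:exist}
Let $\eps>0$ and $\theta\ge0$. The scheme \eqref{eq:scheme} is uniquely
solvable, conserves $\int u^m$, and satisfies $E_\eps(u^{m+1})\le E_\eps(u^m)$.
Every sequence $\tau\to0$ has a subsequence along which $u_\tau$ converges in
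$L^2(\T)$, uniformly on $[0,T]$, to a weak solution of \eqref{eq:CH}.
\end{theorem}

The proof is given in Section 6.

\subsection{Main result}
We measure the temperature and the initial error by
\[
 \eta=\theta|\ln\eps|,\qquad
 \Delta_0=\Big(E_\eps(u_0)-\frac\pi2W(\Gamma(0))\Big)_+
 +\|u_0-\chi(0)\|_{L^1}.
\]

\begin{theorem}[Sharp-interface limit]\label{thm:main}
Let $d\ge2$, and let $\gamma$, $\beta$ and $\Gamma(t)$, $0\le t\le T$, be as in
Section 2.1. There are $\eta_0>0$ and $C$ with the following property. If
$0<\eps\le\frac12$, $\eta\le\eta_0$ and $\Delta_0\le1$, then every weak solution
of \eqref{eq:CH} satisfies
\begin{equation}\label{eq:main}
 \sup_{0\le t\le T}\Big(\|u(t)-\chi(t)\|_{L^1}
 +\Big|E_\eps(u(t))-\frac\pi2W(\Gamma(t))\Big|\Big)
 \le C\big(\Delta_0+\sqrt\eps+\eta\big)^{1/2}.
\end{equation}
\end{theorem}

Theorems \ref{thm:exist} and \ref{thm:main} together give the convergence of the
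scheme.

\begin{corollary}
Under the same assumptions,
\[
 \limsup_{\tau\to0}\ \sup_{0\le t\le T}\|u_\tau(t)-\chi(t)\|_{L^1}
 \le C\big(\Delta_0+\sqrt\eps+\eta\big)^{1/2}.
\]
\end{corollary}

\begin{remark}
Suitable data exist. For small $\eps$, take $u_0=\sin\big(s/(\eps\gamma(\bn))\big)$
where $|s|\le\frac\pi2\eps\gamma(\bn)$, and $u_0=\chi$ elsewhere. In the layer,
$\bp=\rho(\bN+O(\eps))$. Moreover $\int\rho^2=\frac\pi2W(\Gamma(0))+O(\eps)$ and
$G\le0$. Hence $\Delta_0=O(\eps)$.
\end{remark}

\begin{remark}
For $\gamma(\bp)=|\bp|$ and $\beta\equiv1$, equation \eqref{eq:CH} is the model
of \cite{CENC}, with the factor $c_0^2=\pi^2/16$ absorbed into the time scale.
Both regimes considered there, $\theta=0$ and $\theta=O(\eps^\alpha)$, satisfy
$\eta\to0$.
\end{remark}

\section{Proof of the error estimate}

In this section and the next, $u$ is a weak solution under the assumptions of
Theorem \ref{thm:main}. From
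$|G(u)|\le C(1-u^2)(1+|\ln(1-u^2)|)$ we obtain
\begin{equation}\label{eq:Fclose}
 |2F(u)-(1-u^2)|\le C\eta\,(1-u^2+\eps^4),\qquad |u|\le1 .
\end{equation}
For small $\eta_0$, the energy inequality therefore gives
\begin{equation}\label{eq:apriori}
\begin{gathered}
 \sup_t\big(\|\bp\|^2+\|\rho\|^2\big)+\int_0^T\|\bj\|^2\,dt\le C,\\
 E_\eps(u)=\frac12\int\big(\gamma(\bp)^2+\rho^2\big)+O(\eta).
\end{gathered}
\end{equation}
Let $\psi=\int_0^u\sqrt{1-v^2}\,dv$. Then $\psi=\pm c_0$ at $u=\pm1$, so
\begin{equation}\label{eq:psi}
 \nabla\psi=\rho\,\bp,\qquad |c_0u-\psi|\le C\eps\rho^2,\qquad
 \|c_0u-\psi\|_{L^1}\le C\eps .
\end{equation}

The relative energy density is
\[
 e=\tfrac12\gamma(\bp)^2+\tfrac12\rho^2-\rho\,\bXi\cdot\bp .
\]
By convexity $\bXi\cdot\bp\le\gamma(\bp)$, so $e\ge\frac12(\gamma(\bp)-\rho)^2\ge0$.
The time derivative of $\int e$ will produce the remainder
\begin{equation}\label{eq:R}
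 R=-\rho\,\bp\cdot D_t\bXi-\bp\cdot\nabla\bB\,\big(Da(\bp)-\rho\bXi\big)
\end{equation}
and the two vector fields
\begin{equation}\label{eq:y}
 \by_1=\sqrt{\beta_u}\,(\rho\nabla\phi-k\bp),\qquad
 \by_2=\bA\bp/\sqrt{\beta_u}\,.
\end{equation}
Both fields approximate $-\bj$. The proof rests on the next two statements.

\begin{lemma}[Local estimate]\label{lem:local}
Almost everywhere,
\[
 \Big|R-\frac g2\big(\rho^2-\gamma(\bp)^2\big)\Big|\le Ce,\qquad
 |\by_1-\by_2|^2\le C(e+\eps).
\]
\end{lemma}

Pointwise, the discrepancy $\rho^2-\gamma(\bp)^2$ is only of the order of
$\sqrt e$, which is not enough for Gronwall's inequality. Since $g\ge0$, an
upper bound suffices.

\begin{theorem}[One-sided discrepancy estimate]\label{thm:disc}
For almost every $t$,
\[
 \int g\,\big(\rho^2-\gamma(\bp)^2\big)
 \le C\int e+C\big(\sqrt\eps+\eta+\eps\|\bj\|\big).
\]
\end{theorem}

Theorem \ref{thm:disc} is proved in Section 5.

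\subsection{Two flux identities}
The first identity expresses the variation of the energy along $\bB$ through
the flux alone.

\begin{lemma}\label{lem:inner}
For almost every $t$,
\[
 \int\bp\cdot\nabla\bB\,Da(\bp)=-\int\bj\cdot\by_2+O(\eps\|\bj\|).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:A2}, the left-hand side equals
\[
 -\int\bj\cdot\by_2
 -\int_{\{|u|<1\}}\frac{c_0u-\psi}{\sqrt{\beta_u}\,\rho}\;\bj\cdot\bB .
\]
By \eqref{eq:psi}, the last integral is at most $C\eps\|\rho\|\|\bj\|$ in
absolute value.
\end{proof}

The second identity says that the flux across the layer is weakly small.

\begin{lemma}\label{lem:normal}
For all $t\in[0,T]$,
$\displaystyle\Big|\int_0^t\!\!\int k\sqrt{\beta_u}\;\bj\cdot\bp\Big|\le C\eps$.
\end{lemma}

\begin{proof}
For $\nu>0$ define $\Theta$ by $\Theta''(u)=(1-u^2+\nu)^{-1/2}$ and
$\Theta(0)=\Theta'(0)=0$. Then $|\Theta|,|\Theta'|\le\pi/2$ on $[-1,1]$. Since
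$u\in L^2(H^1)$ and $\partial_tu\in L^2(H^{-1})$, the chain rule gives
\[
 c_0\frac{d}{dt}\int k\,\Theta(u)=c_0\int\partial_tk\,\Theta(u)
 -\int\sqrt{\beta_u}\,\rho\,\bj\cdot
 \big(k\,\Theta''(u)\nabla u+\Theta'(u)\nabla k\big).
\]
Multiply by $\eps$ and integrate in time. As $\nu\to0$, the field
$\eps\rho\,\Theta''(u)\nabla u$ tends to $\bp$ and is dominated by $|\bp|$. All
the other terms are $O(\eps)$ by \eqref{eq:apriori}.
\end{proof}

\subsection{Proof of the local estimate}
Outside $U$ the quantities $R,g,\by_1,\by_2$ vanish. In $U$ put
$\bq=\bp-\rho\bN$ and
\[
 e_0=a(\bp)+\tfrac12\rho^2-\rho\,\bxi\cdot\bp
 =a(\bp)-a(\rho\bN)-Da(\rho\bN)\cdot\bq .
\]
By \eqref{eq:breg}, $c|\bq|^2\le e_0\le C|\bq|^2$. Since
$e=\zeta e_0+(1-\zeta)(a(\bp)+\rho^2/2)$, it follows from \eqref{eq:cut} that
\begin{equation}\label{eq:coerc}
 |\bq|^2+s^2\big(|\bp|^2+\rho^2\big)\le Ce\qquad\text{in }U.
\end{equation}

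Let $\bL=(\nabla\bB)^T\bN$. By \eqref{eq:transport} and
$D^2\gamma(\bn)\bn=\boldsymbol0$,
\[
 D_t\bXi=\lambda s\zeta'\bxi
 +\zeta\,D^2\gamma(\bn)\big(s\nabla\lambda-(\nabla\bB)^T\bn\big).
\]
Here $s\zeta'=O(s^2)$, $D^2\gamma(\bn)\bp=D^2\gamma(\bn)\bq$ and
$D^2\gamma(\bN)=\gamma(\bn)D^2\gamma(\bn)$. With \eqref{eq:coerc} this gives
\begin{equation}\label{eq:R1}
 \rho\,\bp\cdot D_t\bXi=-\rho\,\bL\cdot D^2\gamma(\bN)\bq+O(e).
\end{equation}
Next we claim that
\[
 \rho\,\big|Da(\bp)-Da(\rho\bN)-D^2a(\bN)\bq\big|\le C|\bq|^2 .
\]
If $|\bq|<\rho|\bN|/2$, this is Taylor's theorem together with homogeneity.
Otherwise it follows from the Lipschitz continuity of $Da$. Since
$Da(\rho\bN)=\rho\bXi+O(s^2\rho)$ and $(\nabla\bB)^T\bp=\rho\bL+O(|\bq|)$, we
obtain
\begin{equation}\label{eq:R2}
 \bp\cdot\nabla\bB\,\big(Da(\bp)-\rho\bXi\big)
 =\rho\,\bL\cdot D^2a(\bN)\bq+O(e).
\end{equation}
Now $D^2a(\bN)=\bxi\bxi^T+D^2\gamma(\bN)$, so \eqref{eq:R1} and \eqref{eq:R2}
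give
\[
 R=-\rho\,(\bxi\cdot\bq)(\bxi\cdot\bL)+O(e).
\]
By \eqref{eq:match}, $\bxi\cdot\bL=g+O(|s|)$. By the definition of $e_0$,
$\rho\,\bxi\cdot\bq=\frac12(\gamma(\bp)^2-\rho^2)-e_0$. Together with
\eqref{eq:coerc}, this proves the first estimate.

For the second estimate, note that
\[
 \rho\,|\beta_u-\beta(\bn)|\le C(|\bq|+\sqrt\eps).
\]
Indeed, if $|\nabla u|\ge1$, then
$\rho|\bN|\,\big|\bp/|\bp|-\bn\big|\le2|\bq|$. If $|\nabla u|<1$, then
$\rho|\bN|\le|\bq|+\sqrt\eps$. Hence
\[
 \sqrt{\beta_u}\,(\by_1-\by_2)
 =\rho\big[\beta(\bn)(\nabla\phi-k\bN)-\bA\bN\big]+O(|\bq|+\sqrt\eps),
\]
and \eqref{eq:match} and \eqref{eq:coerc} finish the proof. \qed

\subsection{Proof of main result}
Define
\[
 \mathcal H=\int e+c_0\int|u-\chi|\,|\vartheta|,\qquad
 \mathcal E=E_\eps(u)+c_0\int u\phi+c_0\int|\vartheta| .
\]
The first functional is nonnegative. The second can be differentiated with the
help of Definition \ref{def:weak}. Since
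$|u-\chi||\vartheta|=(\chi-u)\vartheta$, \eqref{eq:apriori} and \eqref{eq:psi}
give
\begin{equation}\label{eq:EH}
 \mathcal E=\mathcal H+O(\eps+\eta).
\end{equation}
Since $\int\chi\,\nabla\cdot\bXi=-2W(\Gamma)$, we also have
\begin{equation}\label{eq:EW}
 \mathcal E=E_\eps(u)-\frac\pi2W(\Gamma)+c_0\int(u-\chi)\phi .
\end{equation}
In particular $\mathcal H(0)\le C(\Delta_0+\eps+\eta)$.

By (i) and (iii) of Definition \ref{def:weak},
\begin{equation}\label{eq:step1}
 \mathcal E(t)-\mathcal E(0)\le\int_0^t\Big(-\|\bj\|^2
 -\int\sqrt{\beta_u}\,\rho\,\bj\cdot\nabla\phi+I_1+I_2\Big)dt',
\end{equation}
where
\[
 I_1=c_0\int u\,\partial_t\nabla\cdot\bXi,\qquad
 I_2=c_0\int(\chi-u)\,\partial_t\vartheta .
\]
We shall use the following consequence of \eqref{eq:AB}: for smooth $v$,
\begin{equation}\label{eq:stokes}
 \int v\,\bB\cdot\nabla\psi=-\int\rho\,\nabla v\cdot\bA\bp .
\end{equation}

The field $\nabla\bB\,\bXi-\nabla\bXi\,\bB+(\nabla\cdot\bXi)\bB$ is the
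divergence of an antisymmetric matrix field, so it is orthogonal to
$\nabla\psi$ in $L^2$. Integrating \eqref{eq:R}, we therefore find
\[
 \int R=\int\psi\,\partial_t\nabla\cdot\bXi
 -\int(\nabla\cdot\bXi)\,\bB\cdot\nabla\psi-\int\bp\cdot\nabla\bB\,Da(\bp).
\]
By \eqref{eq:psi}, \eqref{eq:stokes} and Lemma \ref{lem:inner},
\begin{equation}\label{eq:I1}
 I_1=\int R-\int\rho\,\nabla(\nabla\cdot\bXi)\cdot\bA\bp-\int\bj\cdot\by_2
 +O\big(\eps+\eps\|\bj\|\big).
\end{equation}
In $I_2$ write $\partial_t\vartheta=D_t\vartheta-\bB\cdot\nabla\vartheta$. We
have $|D_t\vartheta|\le C|\vartheta|$ by \eqref{eq:transport}, and
$\int\chi\bB\cdot\nabla\vartheta=\int\bB\cdot\nabla|\vartheta|=0$. Hence
\begin{equation}\label{eq:I2}
 I_2=\int\psi\,\bB\cdot\nabla\vartheta+O(\mathcal H+\eps)
 =\int\rho\,\nabla\vartheta\cdot\bA\bp+O(\mathcal H+\eps).
\end{equation}

Because $\bp\cdot\bA\bp=0$, we have $\by_1\cdot\by_2=\rho\nabla\phi\cdot\bA\bp$.
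By Lemma \ref{lem:normal}, we may replace $\sqrt{\beta_u}\rho\nabla\phi$ by
$\by_1$ in \eqref{eq:step1} at the cost $O(\eps)$. Inserting \eqref{eq:I1} and
\eqref{eq:I2}, we arrive at
\[
 \mathcal E(t)-\mathcal E(0)\le\int_0^t\Big(
 -\int(\bj+\by_1)\cdot(\bj+\by_2)+\int R+C\mathcal H\Big)dt'+C\eps .
\]
Now
\[
 -(\bj+\by_1)\cdot(\bj+\by_2)\le
 -\tfrac12|\bj+\by_2|^2+\tfrac12|\by_1-\by_2|^2 .
\]
Lemma \ref{lem:local}, Theorem \ref{thm:disc} and \eqref{eq:EH} thus yield
\[
 \mathcal H(t)+\frac12\int_0^t\|\bj+\by_2\|^2\,dt'
 \le C\big(\Delta_0+\sqrt\eps+\eta\big)+C\int_0^t\mathcal H\,dt' .
\]
By Gronwall's inequality,
\begin{equation}\label{eq:final}
 \sup_{0\le t\le T}\mathcal H(t)+\int_0^T\|\bj+\by_2\|^2\,dt
 \le C\big(\Delta_0+\sqrt\eps+\eta\big).
\end{equation}

For every $\ell>0$, splitting $\T$ at $|s|=\ell$ and using \eqref{eq:cut} gives
$\|u-\chi\|_{L^1}\le C(\ell+\mathcal H/\ell)$. Hence
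$\|u-\chi\|_{L^1}\le C\mathcal H^{1/2}$. The bound for the energy then follows
from \eqref{eq:EH} and \eqref{eq:EW}. This proves Theorem \ref{thm:main}. \qed

\section{The one-sided discrepancy estimate}

We prove Theorem \ref{thm:disc} by testing the definition of $w$ with a
variation that stretches the layer. The stretching is anchored at one edge of
the layer, and the sign of $w$ decides which edge. In this way the two terms
that cannot be estimated both have a favourable sign. Throughout, $t$ is a time
at which $u\in H^2$, $\bj\in L^2$ and Definition \ref{def:weak}(ii) holds.

\subsection{A test function adapted to the chemical potential}
Let $u_1=\sqrt{1-\eps^4}$ and $I=[-u_1,u_1]$. On $I$ put $f=\sqrt{2F}$, which is
even. For small $\eta_0$, \eqref{eq:Fclose} gives
\begin{equation}\label{eq:f}
 |f^2-(1-u^2)|\le C\eta(1-u^2)\le\tfrac12(1-u^2)\qquad\text{on }I.
\end{equation}
Moreover $F'(u)=-u+\theta\operatorname{artanh}u$, and
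$0\le\operatorname{artanh}u\le Cu|\ln\eps|$ on $[0,u_1]$. So, again for small
$\eta_0$,
\begin{equation}\label{eq:fprime}
 -1/f\le f'\le0\qquad\text{on }[0,u_1].
\end{equation}

Let $\omega=\omega(u)\in[0,1]$ be a smooth even function that is supported in
$I$, is nonincreasing on $[0,1]$, equals $1$ where $1-u^2\ge2\eps^4$, and
satisfies $|\omega'|\le C\eps^{-4}$. Then
\begin{equation}\label{eq:omega}
 |\omega'|f^2\le C,\qquad f\le C\eps^2\quad\text{where }\omega'\ne0 .
\end{equation}
Define
\[
 z(u)=\int_0^u\frac{dv}{f(v)},\qquad K=z(u_1),\qquad
 S=\max\{-1,\min\{1,w\}\},\qquad h=z(u)+KS .
\]
By \eqref{eq:f}, $K\le C$, and $|h|\le2K$ on $\{u\in I\}$.

\begin{lemma}\label{lem:signs}
On $\{u\in I\}$ we have
\[
 wh\ge-2K,\qquad hf'\le C,\qquad -C/f\le\omega'fh\le C .
\]
\end{lemma}

\begin{proof}
If $|w|\ge1$, then $h=z\pm K$ has the sign of $w$, so $wh\ge0$. Otherwise
$|wh|\le2K$.

For the other bounds, let $u\ge0$; the case $u\le0$ is symmetric. By
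\eqref{eq:f},
\[
 h\ge-\int_u^{u_1}\frac{dv}{f(v)}\ge-Cf(u).
\]
Both $f'$ and $\omega'$ are nonpositive. The upper bounds are therefore trivial
where $h\ge0$. Where $h<0$ they follow from \eqref{eq:fprime} and
\eqref{eq:omega}. The lower bound follows from \eqref{eq:omega} and $|h|\le2K$.
\end{proof}

We need to differentiate $S$. Take $f_1\in C_c^1(-1,1)$ equal to $1$ near $I$.
By Definition \ref{def:weak}(ii) and Lemma \ref{lem:A1}, $f_1(u)w\in W^{1,4/3}$.
On $\{u\in I\}$ this function equals $w$ and its gradient equals $\nabla w$. We
use it in place of $w$ in the definition of $S$. Then
\begin{equation}\label{eq:gradS}
 \rho\,|\nabla S|\le C|\bj|\qquad\text{on }\{u\in I\}.
\end{equation}
In particular $\omega fh$ and $\omega f^2h$, extended by zero, belong to
$H^1(\T)$.

\subsection{Proof of Theorem \ref{thm:disc}}
On $\{u\in I\}$ put
\[
 \tilde\rho=f/\sqrt\eps,\qquad
 \tilde e=\tfrac12\gamma(\bp)^2+\tfrac12\tilde\rho^2-\tilde\rho\,\bXi\cdot\bp .
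\]
As for $e$, we have $\tilde e\ge\frac12(\gamma(\bp)-\tilde\rho)^2$. By
\eqref{eq:f},
\begin{equation}\label{eq:tilde}
 |\tilde\rho^2-\rho^2|\le C\eta\rho^2,\qquad
 \tilde e\le e+C\eta(\rho^2+|\bp|^2).
\end{equation}

Test the definition of $w$ with $\varphi=g\,\omega fh$. We have $F'=ff'$,
$fz'=1$, $\eps Da(\nabla u)\cdot\nabla u=\gamma(\bp)^2$ and
\[
 \nabla\varphi=g\,(\omega hf'+\omega+\omega'fh)\nabla u
 +\omega f\,(h\nabla g+gK\nabla S).
\]
By \eqref{eq:gradS} and \eqref{eq:apriori}, the last term contributes at most
\[
 C\eps\int\omega\,\rho|\bp|(1+|\nabla S|)\le C\eps(1+\|\bj\|).
\]
Therefore
\begin{equation}\label{eq:test1}
 \int w\varphi=\int g\Big[\omega hf'\big(\gamma(\bp)^2+\tilde\rho^2\big)
 +(\omega+\omega'fh)\gamma(\bp)^2\Big]+O\big(\eps+\eps\|\bj\|\big).
\end{equation}
Next expand $\int\nabla\cdot(g\,\omega f^2h\,\bXi)=0$, using
$f\nabla u=\tilde\rho\,\bp$. The terms in which the derivative falls on $g\bXi$
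or on $S$ are bounded by
$C\eps\int\omega\rho^2(1+|\nabla S|)\le C\eps(1+\|\bj\|)$. Hence
\begin{equation}\label{eq:test2}
 0=\int g\,\big(2\omega hf'+\omega+\omega'fh\big)\,\tilde\rho\,\bXi\cdot\bp
 +O\big(\eps+\eps\|\bj\|\big).
\end{equation}
Put
\[
 Z=\gamma(\bp)^2-\tilde\rho\,\bXi\cdot\bp
 =\tilde e+\tfrac12\big(\gamma(\bp)^2-\tilde\rho^2\big).
\]
Subtracting \eqref{eq:test2} from \eqref{eq:test1} and rearranging, we get
\begin{equation}\label{eq:key}
\begin{aligned}
 \frac12\int g\,\omega\big(\tilde\rho^2-\gamma(\bp)^2\big)
 ={}&-\int w\varphi+\int g\,\omega(1+2hf')\,\tilde e\\
 &+\int g\,\omega'fh\,Z+O\big(\eps+\eps\|\bj\|\big).
\end{aligned}
\end{equation}

We bound the three integrals on the right from above, using $g\ge0$ and Lemma
\ref{lem:signs}. First,
\[
 -\int w\varphi\le2K\int g\,\omega f\le C\sqrt\eps\int\rho\le C\sqrt\eps .
\]
Second, $g\,\omega(1+2hf')\tilde e\le C\tilde e$. Third, we have
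$-\frac12\tilde\rho^2\le Z\le C(\tilde e+\tilde\rho^2)$. Treating the two signs
of $Z$ separately and using \eqref{eq:omega}, we find that, where
$\omega'\neq0$,
\[
 \omega'fh\,Z\le C(\tilde e+\tilde\rho^2)+C\tilde\rho^2/f\le C(\tilde e+\eps).
\]
By \eqref{eq:tilde}, the right-hand side of \eqref{eq:key} is therefore at most
$C\int e+C(\sqrt\eps+\eta+\eps\|\bj\|)$.

Finally, $(1-\omega)\rho^2\le2\eps^3$, so
\[
 \rho^2-\gamma(\bp)^2\le\omega\big(\tilde\rho^2-\gamma(\bp)^2\big)
 +C\eta\rho^2+2\eps^3\qquad\text{on }\T.
\]
Multiplying by $g$ and integrating completes the proof. \qed

\section{Existence of weak solutions}

We prove Theorem \ref{thm:exist}. Related existence results are in
\cite{EG,GKS}. We give the argument because we need the exact dissipation rate
and a mobility that depends on $\nabla u$. In this section constants may depend
on $\eps$, $\theta$ and $u_0$, but not on $\tau$.

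\subsection{Estimates for the scheme}
The functional in \eqref{eq:scheme} is strictly convex, continuous and coercive
on the closed convex set $\mathcal K$. So it has a unique minimizer, and mass is
conserved. Define $w^{m+1}\in H^1$, up to a constant, and $\bj^{m+1}$ by
\begin{equation}\label{eq:disc1}
 \frac{u^{m+1}-u^m}{\tau}=\nabla\cdot(M^m\nabla w^{m+1}),\qquad
 \bj^{m+1}=\sqrt{M^m}\,\nabla w^{m+1}.
\end{equation}
The derivative of the last term in \eqref{eq:scheme} at $u^{m+1}$ is
$-w^{m+1}$. By convexity, $u^{m+1}$ also minimizes over $\mathcal K$ the
functional
\[
 \mathcal J(v)=\int\Big(\eps a(\nabla v)+\frac\theta\eps G(v)-\sigma v\Big),
 \qquad \sigma=w^{m+1}+\frac{u^m}\eps .
\]
The inequality $\mathcal J(u^{m+1})\le\mathcal J(u^m)$ and the concavity of
$-u^2/2$ give
\begin{equation}\label{eq:disc2}
 E_\eps(u^{m+1})-E_\eps(u^m)\le\int w^{m+1}(u^{m+1}-u^m)
 =-\tau\|\bj^{m+1}\|^2 .
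\end{equation}
Thus $u^m$ is bounded in $H^1$ and $\sum_m\tau\|\bj^{m+1}\|^2\le C$. By
\eqref{eq:disc1}, $\|u^l-u^m\|_{H^{-1}}\le C(|l-m|\tau)^{1/2}$, and
interpolation gives
\begin{equation}\label{eq:holder}
 \|u^l-u^m\|\le C(|l-m|\tau)^{1/4}.
\end{equation}
Since $\delta=\tau^{1/4}$, it follows that
\begin{equation}\label{eq:Q}
 Q^m:=\frac{1-(u^{m+1})^2+\delta}{1-(u^m)^2+\delta}
 \le1+\frac{2|u^{m+1}-u^m|}{\delta},\qquad \|Q^m\|\le C .
\end{equation}

Next we estimate second derivatives. Write $v=u^{m+1}$ and
$v_{\boldsymbol h}=v(\cdot+\boldsymbol h)\in\mathcal K$. By uniform convexity and
translation invariance,
\[
 c\|\nabla(v_{\pm\boldsymbol h}-v)\|^2
 \le\mathcal J(v_{\pm\boldsymbol h})-\mathcal J(v)
 =-\int\sigma\,(v_{\pm\boldsymbol h}-v).
\]
Adding the two inequalities gives
$c\|\nabla(v_{\boldsymbol h}-v)\|^2\le
\int(\sigma_{\boldsymbol h}-\sigma)(v_{\boldsymbol h}-v)$.
Hence $v\in H^2$ and
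\[
 c\|D^2v\|^2\le\int\nabla\sigma\cdot\nabla v
 \le C+\|\bj^{m+1}\|\Big(\int\frac{|\nabla v|^2}{M^m}\Big)^{1/2}.
\]
By Lemma \ref{lem:A1} and \eqref{eq:Q}, the last integral is at most
$C\|D^2v\|\,\|Q^m\|\le C\|D^2v\|$. Young's inequality yields
\begin{equation}\label{eq:H2}
 \|D^2u^{m+1}\|^2\le C\big(1+\|\bj^{m+1}\|^2\big).
\end{equation}

Finally, vary $\mathcal J$ in directions of mean zero that are finite sums of
terms $f(v)\varphi$, with $f\in C^1_c(-1,1)$ and $\varphi$ smooth. After a
constant is added to $w^{m+1}$, this gives
\begin{equation}\label{eq:EL}
 w^{m+1}=-\eps\nabla\cdot Da(\nabla u^{m+1})
 +\frac1\eps\big(\theta G'(u^{m+1})-u^m\big)
 \quad\text{on }\{|u^{m+1}|<1\}.
\end{equation}

\subsection{Passage to the limit}
Let $u_\tau^-$, $M_\tau$, $w_\tau$ and $\bj_\tau$ equal $u^m$, $M^m$, $w^{m+1}$
and $\bj^{m+1}$ on $(m\tau,(m+1)\tau]$. By \eqref{eq:holder} and the $H^1$
bound, along a subsequence $u_\tau$ and $u_\tau^-$ converge in $L^2$, uniformly
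in time, to some $u\in C([0,T];L^2)$.

By \eqref{eq:H2}, $u_\tau$ converges weakly in $L^2(H^2)$. By interpolation,
$u_\tau$ and $u_\tau^-$ converge strongly in $L^2(H^1)$. Passing to a further
subsequence, we may assume that they and their gradients converge almost
everywhere, and that $\bj_\tau\rightharpoonup\bj$ in $L^2$. Then
$\sqrt{M_\tau}\to c_0^{-1}\sqrt{\beta_u}\,\rho$ boundedly almost everywhere. So
\eqref{eq:disc1} gives (i) of Definition \ref{def:weak}, and \eqref{eq:disc2}
gives (iii) by lower semicontinuity.

For (ii), fix $f\in C_c^1(-1,1)$ and start from
\[
 \nabla\big(f(u_\tau)w_\tau\big)=\frac{f(u_\tau)}{\sqrt{M_\tau}}\,\bj_\tau
 +w_\tau f'(u_\tau)\nabla u_\tau .
\]
We have $\nabla\cdot Da(\nabla u_\tau)\rightharpoonup\nabla\cdot Da(\nabla u)$
in $L^2$, while $f(u_\tau)$ and $f'(u_\tau)\nabla u_\tau$ converge strongly in
$L^2$. By \eqref{eq:EL}, the two terms containing $w_\tau$ converge as
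distributions. The factor $f(u_\tau)/\sqrt{M_\tau}$ converges almost everywhere.
It is bounded in $L^4$, because $f(u^{m+1})^2/M^m\le CQ^m$. So it converges
strongly in $L^2$, and the limit identity holds in space-time. Taking a
countable dense family of functions $f$ and of test functions gives (ii). \qed

\section{Conclusions}
We proved that the degenerate Cahn--Hilliard equation with the double obstacle
or low-temperature logarithmic potential converges to anisotropic surface
diffusion. The result holds in all dimensions and for all smooth weak
anisotropies. It applies to every weak solution that satisfies the energy
inequality, and hence to the limits of a structure-preserving scheme. The flux
matrix removes the need for a bound on the chemical potential. A suitable
tangential velocity gives the remaining stretching term a sign, which reduces
the problem to a one-sided discrepancy estimate.

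The theorem has limits. It describes the phase field only while the sharp
interface stays smooth and embedded, so it does not identify the motion after a
change of topology. We do not expect the exponent in \eqref{eq:main} to be
optimal, and the corollary gives no explicit relation between $\tau$ and $\eps$.
Polynomial potentials, strong anisotropy and contact lines are not treated.

\appendix
\section{Two lemmas on degenerate layers}

The first inequality is classical; see \cite{LV}.

\begin{lemma}\label{lem:A1}
If $u\in H^2(\T)$, $|u|\le1$ and $0<\delta\le1$, then
\[
 \Big\|\frac{|\nabla u|^2}{1-u^2+\delta}\Big\|\le C\|D^2u\| ,
\]
with $C$ depending only on $d$. In particular $\nabla u\in L^4$.
\end{lemma}

\begin{proof}
For smooth $v>0$, integration by parts gives
\[
 \int\frac{(\partial_iv)^4}{v^2}=3\int\frac{(\partial_iv)^2\,\partial_i^2v}{v}.
\]
By the Cauchy--Schwarz inequality, the left-hand side is at most
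$9\|\partial_i^2v\|^2$. Apply this to mollifications of $1+\delta\pm u$, and use
Fatou's lemma together with $1-u^2\ge1-|u|$.
\end{proof}

\begin{lemma}\label{lem:A2}
Let $u$ be a weak solution, $\psi=\int_0^u\sqrt{1-v^2}\,dv$, and
\[
 \bY=\Big(u-\frac\psi{c_0}\Big)\bB+\frac1{c_0}\bA\nabla\psi .
\]
Then, for almost every $t$,
\[
 \int\bp\cdot\nabla\bB\,Da(\bp)=-\int_{\{|u|<1\}}\nabla w\cdot\bY .
\]
\end{lemma}

\begin{proof}
Let $f\in C_c^1(-1,1)$. By Lemma \ref{lem:A1}, $f(u)w$ lies in $L^2$, its
gradient lies in $L^{4/3}$, and $u\in W^{1,4}$. We may therefore test Definition
\ref{def:weak}(ii) with $\bB$ and, after mollifying $u$, with $\bA\nabla u$.
Using \eqref{eq:AB} and $\nabla u\cdot\bA\nabla u=0$, we get
\begin{align*}
 \int f(u)\,\nabla w\cdot\bB&=-\int wf'(u)\,\bB\cdot\nabla u,\\
 \int f(u)\,\nabla w\cdot\bA\nabla u&=-\int wf(u)\,\bB\cdot\nabla u .
\end{align*}
Choose $\omega_l\in C_c^\infty(-1,1)$ with $0\le\omega_l\le1$, $\omega_l=1$ on
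$[-1+1/l,1-1/l]$ and $|\omega_l'|\le C/(1-u^2)$. Take
$f=\omega_l\,(u-\psi/c_0)$ in the first identity and
$f=\omega_l\sqrt{1-u^2}/c_0$ in the second. Their sum is
\[
 \int\omega_l(u)\,\nabla w\cdot\bY=-\int w\,h_l(u)\,\bB\cdot\nabla u,\qquad
 h_l=\omega_l+\omega_l'\,\Big(u-\frac{\psi}{c_0}\Big).
\]
The functions $h_l$ are uniformly bounded and tend to $1$ on $(-1,1)$. The part
$F'(u)/\eps$ of $w$ contributes nothing to the right-hand side, because
$F'(u)h_l(u)\nabla u$ is a gradient and $\nabla\cdot\bB=0$. On the left,
$|\nabla w\cdot\bY|\le C|\bj|(|\bp|+\eps\rho)$ is integrable. By dominated
convergence,
\begin{align*}
 \int_{\{|u|<1\}}\nabla w\cdot\bY
 &=\eps\int\big(\nabla\cdot Da(\nabla u)\big)\,\bB\cdot\nabla u\\
 &=-\eps\int\bB\cdot\nabla\big(a(\nabla u)\big)
 -\eps\int\nabla u\cdot\nabla\bB\,Da(\nabla u).
\end{align*}
The first integral in the last line vanishes, since $\nabla\cdot\bB=0$. The
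claim follows from the one-homogeneity of $Da$.
\end{proof}

\end{document}
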